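\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=21.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\newtheorem{de}[teo]{Definition}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}\par\nobreak\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\dis}{\mathbb{D}}
\newcommand{\cdis}{\overline{\mathbb{D}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pd}{\partial}
\newcommand{\sq}{\subseteq}
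\newcommand{\eps}{\varepsilon}

\title[Harmonic maps with continuous boundary values]{Harmonic maps between hyperbolic spaces with continuous boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem at infinity for harmonic maps between real hyperbolic spaces, with boundary data that are only continuous. First, we solve it for diffeomorphisms of the hyperbolic plane: every homeomorphism of the circle, quasisymmetric or not, is the boundary value of a harmonic diffeomorphism. We then show that the solutions with a given boundary value are dense among all harmonic diffeomorphisms. Finally, in all dimensions, we find a harmonic extension of every continuous map for which the preimages of small balls satisfy a logarithmic bound.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Historical background}
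The Dirichlet problem at infinity asks which continuous maps $h\colon\pd\hyp^m\to\pd\hyp^n$ are boundary values of harmonic maps $\hyp^m\to\hyp^n$. Li and Tam solved it for $C^1$ maps with nowhere vanishing differential \cite{lt2}. See also \cite{aku} for smooth diffeomorphisms of the circle, and \cite{stw} for certain data with singular points.

Schoen conjectured that every quasisymmetric homeomorphism of the circle has a quasiconformal harmonic extension \cite{schoen}. This was proved by Markovi\'c \cite{mar17}. The higher-dimensional version is due to Markovi\'c \cite{mar15}, Lemm--Markovi\'c \cite{lm} and Benoist--Hulin \cite{bh1}. Later work covers quasiregular boundary maps \cite{ps}, coarse embeddings \cite{bh2} and non-collapsing Lipschitz maps \cite{tos}. These results find a harmonic map at bounded distance from a given coarsely Lipschitz map, and so they require a control on $h$ at every point and every scale.

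Anti-de Sitter geometry suggests that such a control may be unnecessary. Bonsante and Schlenker used maximal surfaces in $\hyp^{2,1}$ to construct minimal Lagrangian extensions of quasisymmetric maps \cite{bonsch}. Trebeschi then proved that \emph{every} admissible boundary, and in particular the graph of any orientation-preserving circle homeomorphism, spans exactly one entire maximal surface, which is automatically complete \cite{tre}. That theorem does not solve the harmonic problem, because it gives no control on the conformal structure of the surface. To our knowledge, it has remained open whether every homeomorphism of the circle has a harmonic extension.

\subsection*{Main results}
We call a continuous map $\sph^1\to\sph^1$ \emph{monotone} if it has degree one and lifts to a non-decreasing function on $\R$. Such a map may be constant on arcs. Our first result determines all the boundary values of harmonic diffeomorphisms.

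\begin{thmx}\label{teo:A}
A continuous map $h\colon\sph^1\to\sph^1$ is the boundary value of an orientation-preserving harmonic diffeomorphism of $\hyp^2$ if and only if it is monotone. In particular, every homeomorphism of $\sph^1$ extends to a homeomorphism of the closed disc which is a harmonic diffeomorphism of $\hyp^2$.
\end{thmx}

Li and Tam found a one-parameter family of harmonic diffeomorphisms extending the identity \cite{lt1}. In fact, uniqueness fails for every datum, and in a strong sense.

\begin{thmx}\label{teo:B}
Let $h\colon\sph^1\to\sph^1$ be monotone. Every orientation-preserving harmonic diffeomorphism of $\hyp^2$ is a locally uniform limit of harmonic diffeomorphisms with boundary value $h$.
\end{thmx}

Next, we turn to arbitrary dimensions $m,n\ge2$ and to data which need not be injective. For $E\sq\sph^{m-1}$, let $\mathcal H^s_\infty(E)$ be the infimum of $\sum r_i^s$ over all coverings of $E$ by open Euclidean balls $B(\xi_i,r_i)$ with $\xi_i\in\sph^{m-1}$.

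\begin{thmx}\label{teo:C}
Let $h\colon\sph^{m-1}\to\sph^{n-1}$ be continuous, let $\beta\in(0,1)$ and $s=m-1-\beta$. Assume that for some $A>0$
\begin{equation}\label{eq:star}\tag{$*$}
\mathcal H^s_\infty\big(\{|h-\omega|\le\eps\}\big)\le A\,|\log\eps|^{-s/\beta}\qquad\text{for all }\omega\in\sph^{n-1},\ \eps\in(0,\tfrac12).
\end{equation}
Then $h$ is the boundary value of a harmonic map $f\colon\hyp^m\to\hyp^n$. Moreover, $d(0,f(z))\le Ce^{\beta d(0,z)}$, where $C$ depends only on $m,\beta,A$.
\end{thmx}

No modulus of continuity is imposed on $h$, and \eqref{eq:star} is not required to persist under rescaling.

\begin{corx}\label{cor:D}
A continuous map $h\colon\sph^{m-1}\to\sph^{n-1}$ is the boundary value of a harmonic map in each of the following cases:
\begin{enumerate}
\item $h$ is injective, and $h^{-1}$ has modulus of continuity $C|\log t|^{-\alpha}$ for some $\alpha>1$;
\item $h$ is H\"older continuous, and for some $C,\gamma>0$ each set $\{|h-\omega|\le\eps\}$ has measure at most $C\eps^\gamma$;
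\item $h$ is real-analytic and not constant.
\end{enumerate}
\end{corx}

Quasisymmetric embeddings fall under (1), and the data of \cite{lt2} under (2). We do not recover the finer conclusions known in those cases, such as quasi-isometry or boundary regularity. Case (3) may also be within reach of \cite{bh2,tos}. We do not settle the Dirichlet problem for all continuous data, see Remark~\ref{oss:open}.

\subsection*{Main ingredients}
Parts of our argument resemble \cite{tre}. There, completeness is a conclusion rather than a hypothesis. It comes from a local estimate which ignores the behaviour at infinity and holds with the same constants around every point. Solutions are compared after arranging that the maximum of their distance is attained in the interior. Together, these facts allow one to identify a limit of solutions through a uniqueness theorem. The link with our problem is that the Bochner equation of a harmonic diffeomorphism is the Gauss equation of a maximal surface in $\hyp^{2,1}$.

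\medskip\noindent\textit{Maximum principle.} We first study the Bochner equation. We obtain a comparison principle with no condition at infinity on the competitor (Theorem~\ref{teo:ord}), and a compactness result (Proposition~\ref{pro:compact}). The uniqueness of complete solutions is due to Wan and Wan--Au \cite{wan,wanau}. We include a proof of the form that we need.

\medskip\noindent\textit{Walls and completeness.} The main new step is to force completeness where there is no boundary. Let $\Omega$ be a subdomain of the disc which reaches the unit circle along finitely many arcs. We choose Hopf differentials which converge in $\Omega$ and blow up along the rest of $\pd\Omega$. The limit metric is then complete on $\Omega$, so uniqueness identifies it. In this way a harmonic diffeomorphism $\Omega\to\hyp^2$ is approximated by harmonic diffeomorphisms of the whole disc (Proposition~\ref{pro:walls}). The use of Runge's theorem to make a metric complete goes back to Jorge and Xavier \cite{jx}.

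\medskip\noindent\textit{Channels.} We take for $\Omega$ a slightly smaller disc with thin channels attached. The channels can be led to any cyclically ordered points of the circle, with almost no effect on the interior. This corrects the boundary value at will, and Theorems~\ref{teo:A} and~\ref{teo:B} follow by iteration. Thin arcs were used to move boundary points of holomorphic curves by Forstneri\v{c} and Wold \cite{fw}.

\medskip\noindent\textit{Higher dimension.} Here we exhaust by bounded solutions and prove an a priori estimate. As in \cite{bh1,tre}, we work at a point where a distance function is maximal. The distance is weighted so that this point is interior, and it is compared with a barrier built from \eqref{eq:star}. The barrier argument is a Phragm\'en--Lindel\"of principle of the kind studied by Dahlberg \cite{dahl}.

\subsection*{Organization of the paper}
Section~\ref{sec:prel} collects the background. Sections~\ref{sec:max} and~\ref{sec:comp} contain the maximum principles and the compactness result. The walls are built in Section~\ref{sec:walls}. Theorems~\ref{teo:A} and~\ref{teo:B} are proved in Section~\ref{sec:plane}, and Theorem~\ref{teo:C} and Corollary~\ref{cor:D} in Section~\ref{sec:high}.

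\section{Harmonic maps between hyperbolic spaces}\label{sec:prel}

\subsection{The ball model}
We identify $\hyp^m$ with the open unit ball of $\R^m$ endowed with the metric $4|dz|^2/(1-|z|^2)^2$, whose distance is denoted $d$. The norm $|\cdot|$ and the balls $B(x,r)$ are Euclidean. A map $f\colon\hyp^m\to\hyp^n$ has \emph{boundary value} $h$ if $f$ and $h$ together define a continuous map on the closed ball. We use three standard facts.
\begin{enumerate}
\item[(H1)] If $f$ is harmonic and $\mathcal C\sq\hyp^n$ is closed and convex, then $d(f,\mathcal C)$ is subharmonic.
\item[(H2)] A sequence of harmonic maps into $\hyp^n$ which is bounded on compact sets has a subsequence converging smoothly on compact sets to a harmonic map. This follows from Cheng's gradient estimate \cite{cheng}.
\item[(H3)] Every continuous map from $\sph^{m-1}$ to the \emph{open} ball $\hyp^n$ is the boundary value of a harmonic map $\hyp^m\to\hyp^n$ \cite{acm}.
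\end{enumerate}

\subsection{The Hopf differential}
In dimension two, harmonicity depends only on the conformal structure of the source. We write $\dis$ for the unit disc when it is the source, and $\dis_\rho=B(0,\rho)$. Until Section~\ref{sec:high}, all diffeomorphisms preserve the orientation. For a bounded simply connected domain $U\sq\C$, we denote by $e^{2w_U}|dz|^2$ its hyperbolic metric, so that $\Delta w_U=e^{2w_U}$.

Let $f\colon U\to\hyp^2$ be harmonic with $f_z\ne0$, and put $\sigma=2/(1-|f|^2)$. Its \emph{data} $(w,q)$ are defined by
\[
e^{2w}=\sigma^2|f_z|^2,\qquad q=\sigma^2f_z\overline{f_{\bar z}}.
\]
The Hopf differential $q\,dz^2$ is holomorphic, and the Bochner equation reads \cite{sy}
\begin{equation}\label{eq:boch}
\Delta w=e^{2w}-|q|^2e^{-2w}.
\end{equation}
The right-hand side is the Jacobian of $f$, the Beltrami coefficient of $f$ has modulus $|q|e^{-2w}$, and
\begin{equation}\label{eq:pull}
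f^*g_{\hyp^2}=q\,dz^2+\big(e^{2w}+|q|^2e^{-2w}\big)|dz|^2+\bar q\,d\bar z^2.
\end{equation}

\begin{de}
A solution $w$ of \eqref{eq:boch} on $U$ is \emph{complete} if $e^{2w}\ge|q|$ and the metric $e^{2w}|dz|^2$ is complete.
\end{de}

If $f$ is a harmonic diffeomorphism of $U$ onto $\hyp^2$, then $w$ is complete. Indeed, the Jacobian is positive, and $f^*g_{\hyp^2}\le4e^{2w}|dz|^2$ by \eqref{eq:pull}.

\begin{teo}[Wan \cite{wan}]\label{teo:wan}
Let $q$ be holomorphic on $\dis$, with $|q|e^{-2w_\dis}$ bounded. Then $q\,dz^2$ is the Hopf differential of a quasiconformal harmonic diffeomorphism of $\dis$ onto $\hyp^2$.
\end{teo}

\begin{de}
We denote by $\PP$ the set of quasiconformal harmonic diffeomorphisms $\dis\to\hyp^2$ for which $q$ is a polynomial.
\end{de}

By Theorem~\ref{teo:wan}, every polynomial occurs. Being quasiconformal, the elements of $\PP$ extend to homeomorphisms of $\cdis$.

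\subsection{Cross-cuts}
We use two theorems of Carath\'eodory \cite[Chapters~1 and~2]{pom}. First, a Riemann map of a Jordan domain extends to a homeomorphism of the closures. Second, let $U_k$ be a decreasing sequence of bounded simply connected domains, and assume that the interior of $\bigcap U_k$ is a domain $U$ containing $0$. Then the Riemann maps $\varphi_k\colon U_k\to\dis$ with $\varphi_k(0)=0$, $\varphi_k'(0)>0$ converge locally uniformly on $U$ to that of $U$. In particular, $w_{U_k}\to w_U$.

A \emph{cross-cut} of a Jordan domain $\Omega$ is a simple arc in $\Omega$ joining two distinct boundary points. It divides $\Omega$ into two components.

\begin{lem}\label{lem:cut}
Let $\Omega$ be a Jordan domain containing $0$, let $\Phi\colon\overline\Omega\to\cdis$ be a homeomorphism, and let $c$ be a cross-cut of $\Omega$ avoiding $0$. Assume that $\operatorname{diam}\Phi(c)\le\delta<1-|\Phi(0)|$, and let $\zeta$ be an endpoint of $\Phi(c)$. Then $\Phi$ maps the component of $\Omega\setminus c$ not containing $0$ into $\overline B(\zeta,\delta)$.
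\end{lem}
\begin{proof}
The set $\dis\setminus\overline B(\zeta,\delta)$ is connected, avoids $\Phi(c)$ and contains $\Phi(0)$. Hence it lies in the image of the component containing $0$.
\end{proof}

Short cross-cuts are provided by the \emph{length--area inequality}. If $\Phi$ is smooth on an open set $V\sq\C$ with $\int_V|\nabla\Phi|^2\le E$, then for all $x\in\C$ and $\tau\in(0,1)$ there is $t\in(\tau^2,\tau)$ such that
\begin{equation}\label{eq:la}
\operatorname{length}\Phi\big(V\cap\pd B(x,t)\big)\le\big(2\pi E/|\log\tau|\big)^{1/2}.
\end{equation}
This is the Cauchy--Schwarz inequality in polar coordinates.

\section{Maximum principles}\label{sec:max}

\subsection{Local estimate}
The following bound does not depend on what the solution does outside a disc.

\begin{lem}\label{lem:local}
Let $w$ solve \eqref{eq:boch} near the closure of $B=B(z_0,r)$, with $|q|\le M$ on $B$. Then $e^{2w(z_0)}\le4r^{-2}+M$.
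\end{lem}
\begin{proof}
The function $X=e^{2(w-w_B)}$ tends to $0$ at $\pd B$, so it has an interior maximum. At that point $\Delta w\le\Delta w_B$. Since $e^{2w_B}\ge4r^{-2}$, this gives $X-\mu^2/X\le1$ with $\mu=Mr^2/4$. Hence $X\le1+\mu$ on $B$, and we evaluate at $z_0$.
\end{proof}

\subsection{Comparison with a complete solution}

\begin{teo}\label{teo:ord}
Let $w$ be a complete solution of \eqref{eq:boch} on a simply connected domain $U$. If $v\in C^2(U)$ satisfies $\Delta v\ge e^{2v}-|q|^2e^{-2v}$, then $v\le w$.
\end{teo}
\begin{proof}
The metric $g=e^{2w}|dz|^2$ is complete, with curvature $-1+|q|^2e^{-4w}\in[-1,0]$. Let $r$ be the $g$-distance from a point $p\in U$. Then $r^2$ is smooth, and $\Delta_gr\le\coth r$ by the Laplacian comparison theorem. The function $u=v-w$ satisfies
\[
\Delta_gu\ge e^{2u}-1\qquad\text{on }\{u>0\}.
\]

\step{1}{Uniform bound}
On $\{r<1\}$ we have $\Delta_g(r^2)\le5$. Hence $\psi=4/(1-r^2)$ satisfies
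\[
\Delta_g\psi\le\frac{52}{(1-r^2)^3}\le\psi^3\le e^{2\psi}-1.
\]
The function $u-\psi$ attains its maximum in $\{r<1\}$. If this maximum were positive, we would have $e^{2u}-1\le\Delta_gu\le\Delta_g\psi\le e^{2\psi}-1$ there, which is absurd. Thus $u(p)\le4$. The bound does not depend on $p$, so $u\le4$ on $U$.

\step{2}{Interior maximum}
Let $\eps>0$. By Step 1 and completeness, $u-\eps\cosh r$ attains its maximum. Since $\Delta_g\cosh r\le2\cosh r$, a positive maximum would give
\[
0\ge\Delta_g(u-\eps\cosh r)\ge2(u-\eps\cosh r)>0.
\]
Therefore $u\le\eps\cosh r$, and we let $\eps\to0$.
\end{proof}

\begin{cor}\label{cor:uni}
On a bounded simply connected domain $U$, Equation~\eqref{eq:boch} has at most one complete solution $w$, and $w\ge w_U$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{teo:ord}, taking for $v$ another complete solution, or $w_U$.
\end{proof}

\section{A compactness result}\label{sec:comp}

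\begin{pro}\label{pro:compact}
Let $U\sq\dis$ be a simply connected domain containing $0$, and let $F$ be a harmonic diffeomorphism of $U$ onto $\hyp^2$, with data $(w,q)$. Let $f_k\in\PP$ have data $(w_k,q_k)$. Assume that
\begin{enumerate}
\item $q_k\to q$ locally uniformly on $U$;
\item $\liminf w_k\ge w_U$ at every point of $U$.
\end{enumerate}
Then, after post-composing each $f_k$ with an isometry, $f_k(0)=F(0)$ and $f_k\to F$ locally uniformly on $U$.
\end{pro}
\begin{proof}
On compact subsets of $U$, the functions $w_k$ are uniformly bounded above by Lemma~\ref{lem:local}, and below by $w_\dis$ (Corollary~\ref{cor:uni}). By elliptic regularity, every subsequence has a further subsequence converging smoothly to a solution $w'$ of \eqref{eq:boch} on $U$. We have $e^{2w'}\ge|q|$, and $w'\ge w_U$ by (2). Hence $w'$ is complete, and $w'=w$ by Corollary~\ref{cor:uni}. So the whole sequence $w_k$ converges to $w$.

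Normalize $f_k$ by an orientation-preserving isometry, so that $f_k(0)=F(0)$ and $(f_k)_z(0)$ is a positive multiple of $F_z(0)$. By \eqref{eq:pull}, the maps $f_k$ are locally uniformly Lipschitz on $U$. By (H2), they subconverge smoothly. Any limit has the same pull-back metric as $F$ and a non-negative Jacobian, so it is $\gamma\circ F$ for an orientation-preserving isometry $\gamma$. The normalization forces $\gamma$ to be the identity.
\end{proof}

\begin{cor}\label{cor:dense}
Every harmonic diffeomorphism of $\dis$ onto $\hyp^2$ is a locally uniform limit of elements of $\PP$.
\end{cor}
\begin{proof}
Take $U=\dis$, and let $q_k$ be the Taylor polynomials of $q$. Condition (2) holds by Corollary~\ref{cor:uni}.
\end{proof}

\section{Walls and completeness}\label{sec:walls}

When $U$ is smaller than $\dis$, condition (2) of Proposition~\ref{pro:compact} is no longer automatic. In this section we show how to enforce it.

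\begin{de}
A Jordan domain $\Omega\sq\dis$ containing $0$ is \emph{admissible} if $\pd\Omega\cap\sph^1$ is a union of finitely many, and at least two, disjoint non-degenerate closed arcs. Its \emph{wall} $W$ is the complement in $\pd\Omega$ of the interiors of these arcs. We put $\Omega^*=\overline\Omega\setminus W$, and we denote by $\varphi\colon\overline\Omega\to\cdis$ the Riemann map with $\varphi(0)=0$ and $\varphi'(0)>0$.
\end{de}

The wall is a finite union of disjoint closed Jordan arcs, with no regularity assumed. Near a point of $\Omega^*\cap\sph^1$, the domains $\Omega$ and $\dis$ coincide.

\begin{pro}\label{pro:walls}
Let $\Omega$ be admissible and $f\in\PP$. There are $f_k\in\PP$ with $f_k(0)=f(0)$ which converge to $f\circ\varphi$, in the Euclidean metric, uniformly on compact subsets of $\Omega^*$.
\end{pro}
\begin{proof}
The map $F=f\circ\varphi$ is a harmonic diffeomorphism of $\Omega$ onto $\hyp^2$. Let $(w,q)$ be its data. By Schwarz reflection, $\varphi$ extends holomorphically across $\Omega^*\cap\sph^1$. Since $q\,dz^2$ is the pull-back of a polynomial differential by $\varphi$, the function $q$ is holomorphic near $\Omega^*$.

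\step{1}{Choice of the Hopf differentials}
Let $I_k$ be the set of points of $\sph^1$ at distance at least $1/k$ from $\varphi(W)$, and put
\[
L_k=\varphi^{-1}\Big(\cdis_{1-1/k}\cup\{r\zeta: r\in[0,1],\ \zeta\in I_k\}\Big).
\]
These are compact subsets of $\Omega^*$, and every compact subset of $\Omega^*$ is eventually contained in them.

For large $k$, the complement of $L_k\cup W$ in $\C$ is connected. Indeed, $\varphi$ maps each component of $\overline\Omega\setminus(L_k\cup W)$ onto an annular sector from which one arc of $\varphi(W)$ has been removed. This arc is strictly shorter than the outer side of the sector, so the component contains points of $\pd\Omega$. These points lie in the closure of the connected set $\C\setminus\overline\Omega$.

The compact sets $L_k$ and $W$ are disjoint. By Runge's theorem, there are polynomials $q_k$ such that
\begin{equation}\label{eq:runge}
|q_k-q|<1/k\ \text{ on }L_k,\qquad |q_k|>k\ \text{ on }W.
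\end{equation}
Let $f_k\in\PP$ have data $(w_k,q_k)$, as given by Theorem~\ref{teo:wan}.

\step{2}{Completeness in the limit}
Let $\Omega'$ be a bounded simply connected domain containing $\overline\Omega$, and take $k$ larger than the maximum of $e^{2w_{\Omega'}}$ on $\overline\Omega$. We claim that $w_k\ge w_{\Omega'}$ on $\Omega$.

On $\pd\Omega\cap\dis\sq W$ we have $e^{2w_k}\ge|q_k|>k$, so $w_k>w_{\Omega'}$ there. Towards $\sph^1$ we have $w_k\ge w_\dis\to+\infty$. Hence, if the claim were false, $w_{\Omega'}-w_k$ would have a positive maximum at a point of $\Omega$. At that point, \eqref{eq:boch} would give
\[
0\ge\Delta(w_{\Omega'}-w_k)\ge e^{2w_{\Omega'}}-e^{2w_k}>0,
\]
which proves the claim.

Since $\Omega$ is a Jordan domain, we can let $\Omega'$ decrease to $\overline\Omega$, for instance through the interiors of the level curves of the exterior Riemann map. Then $w_{\Omega'}\to w_\Omega$, and so $\liminf w_k\ge w_\Omega$. By Proposition~\ref{pro:compact}, we may assume that $f_k(0)=f(0)$ and that $f_k\to F$ locally uniformly on $\Omega$.

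\step{3}{Convergence up to the circle}
It remains to prove that the maps $f_k$ are equicontinuous at every point $x\in\Omega^*\cap\sph^1$. By \eqref{eq:runge}, there are $r,M>0$ such that $|q_k|\le M$ on $V=\dis\cap B(x,r)$ for large $k$. After decreasing $r$, the Beltrami coefficient of $f_k$ satisfies
\[
|q_k|e^{-2w_k}\le Me^{-2w_\dis}\le\tfrac12\qquad\text{on }V.
\]
Hence $|\nabla f_k|^2$ is bounded on $V$ by a fixed multiple of the Euclidean Jacobian. As $f_k$ is injective with values in the unit disc, $\int_V|\nabla f_k|^2$ is uniformly bounded.

By \eqref{eq:la}, for small $\tau$ some cross-cut $\dis\cap\pd B(x,t)$ with $t\in(\tau^2,\tau)$ has an $f_k$-image of length $O(|\log\tau|^{-1/2})$, uniformly in $k$. Since $f_k(0)$ is fixed, Lemma~\ref{lem:cut} shows that $f_k(\cdis\cap B(x,\tau^2))$ has diameter $O(|\log\tau|^{-1/2})$. This is the required equicontinuity.
\end{proof}

\section{Existence in the hyperbolic plane}\label{sec:plane}

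In this section, $\|\cdot\|$ denotes the Euclidean supremum norm.

\subsection{Channels}
We show that an element of $\PP$ can be reparametrized arbitrarily in a thin collar of the circle, up to a small error. The collar does not depend on the reparametrization.

\begin{pro}\label{pro:channel}
Let $f\in\PP$ and $0<8\eps<1-|f(0)|$. Let $\rho\in(\frac12,1)$ be so close to $1$ that $f$ maps subsets of $\cdis$ of diameter at most $3(1-\rho)$ to sets of diameter less than $\eps$. Then, for every homeomorphism $\Psi$ of $\cdis$ which is the identity on $\cdis_\rho$, there is $\tilde f\in\PP$ with
\[
\|\tilde f\circ\Psi-f\|\le8\eps\qquad\text{on }\cdis.
\]
\end{pro}
\begin{proof}
Choose an integer $N\ge2\pi/(1-\rho)$ and put $\theta_j=2\pi j/N$. Define
\begin{align*}
T&=\cdis_{\rho^2}\cup\bigcup_j\{re^{i\theta_j}:0\le r\le1\},\\
S_j&=\{re^{i\theta}:\rho^2\le r\le1,\ \theta_j\le\theta\le\theta_{j+1}\}.
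\end{align*}
Each cell $S_j$ has diameter at most $3(1-\rho)$. For $0<\eta<\pi/N$, let
\[
\Omega_\eta=\Psi\Big(\dis_\rho\cup\bigcup_j\{re^{i\theta}:0\le r<1,\ |\theta-\theta_j|<\eta\}\Big).
\]
This is an admissible domain, made of $\dis_\rho$ and $N$ channels, and $\Psi(T)$ is a compact subset of $\Omega_\eta^*$. Let $\varphi_\eta$ be its Riemann map.

\step{1}{Thin channels are conformally small}
We claim that, for $\eta$ small enough,
\begin{equation}\label{eq:thin}
|\varphi_\eta(\Psi(z))-z|\le2(1-\rho)\qquad\text{for all }z\in T.
\end{equation}
As $\eta\to0$, the domains $\Omega_\eta$ decrease, and the interior of their intersection is $\dis_\rho$. So $\varphi_\eta(z)\to z/\rho$ locally uniformly on $\dis_\rho$. Since $|z/\rho-z|\le1-\rho$, this gives \eqref{eq:thin} on any fixed compact subset of $\dis_\rho$.

Now fix a small $\tau>0$ and let $\eta<\tau^2/2$. For $t\in(\tau^2,\tau)$, the arc $\dis_\rho\cap\pd B(\rho e^{i\theta_j},t)$ is a cross-cut of $\Omega_\eta$ which separates the $j$-th channel from $0$. The Dirichlet integral of $\varphi_\eta$ equals $2\pi$. By \eqref{eq:la} and Lemma~\ref{lem:cut}, the set
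\[
\{\varphi_\eta(\Psi(re^{i\theta_j})):\rho-\tau^2\le r\le1\}
\]
has diameter $O(|\log\tau|^{-1/2})$, uniformly in $\eta$. Its point with $r=\rho-\tau^2$ tends to $(1-\tau^2/\rho)e^{i\theta_j}$ as $\eta\to0$. Taking first $\tau$ and then $\eta$ small, the whole set is as close to $e^{i\theta_j}$ as we wish. This proves \eqref{eq:thin} on the rest of $T$.

\step{2}{Approximation on $T$}
Fix such an $\eta$. By Proposition~\ref{pro:walls}, there is $\tilde f\in\PP$ with $\tilde f(0)=f(0)$ and $|\tilde f-f\circ\varphi_\eta|<\eps$ on $\Psi(T)$. By \eqref{eq:thin} and the choice of $\rho$, the homeomorphism $\Phi=\tilde f\circ\Psi$ of $\cdis$ satisfies
\[
|\Phi-f|<2\eps\qquad\text{on }T.
\]

\step{3}{Approximation on the cells}
The cross-cut $c_j=\pd S_j\cap\dis$ lies in $T$, so $\Phi(c_j)$ has diameter at most $5\eps<1-|\Phi(0)|$. By Lemma~\ref{lem:cut}, $\Phi(S_j)\sq\overline B(\Phi(e^{i\theta_j}),5\eps)$. Hence $|\Phi-f|\le5\eps+2\eps+\eps$ on $S_j$. Since $T$ and the cells cover $\cdis$, the proof is complete.
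\end{proof}

\subsection{Correcting the boundary value}
By a \emph{lift} of a monotone map $h$ we mean a continuous function $a\colon\R\to\R$ with $h(e^{i\theta})=e^{ia(\theta)}$. It satisfies $a(\theta+2\pi)=a(\theta)+2\pi$.

\begin{cor}\label{cor:step}
Let $f\in\PP$, let $a$ be a lift of its boundary value, and let $b$ be a lift of an orientation-preserving homeomorphism of $\sph^1$. For every compact set $K\sq\dis$ and every $\delta>0$, there are $\tilde f\in\PP$ and a lift $\tilde a$ of its boundary value such that
\[
\max_Kd(\tilde f,f)<\delta,\qquad\|\tilde a-b\|<\delta,\qquad\|\tilde f-f\|\le\|a-b\|+\delta.
\]
\end{cor}
\begin{proof}
Take $\eps$ small, and $\rho$ as in Proposition~\ref{pro:channel} with $K\sq\dis_\rho$. For $r\in[0,1]$ put
\[
a_r=(1-\lambda)a+\lambda b,\qquad\lambda=\max\Big\{0,\frac{r-\rho}{1-\rho}\Big\}.
\]
Each $a_r$ is a lift of a homeomorphism. Hence
\[
\Psi(re^{i\theta})=r\exp\big(i\,a_r^{-1}(a(\theta))\big)
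\]
defines a homeomorphism of $\cdis$, which is the identity on $\cdis_\rho$.

The map $F=f\circ\Psi^{-1}$ equals $f$ on $\cdis_\rho$, and $F(e^{i\theta})=e^{ib(\theta)}$. For $r\ge\rho$, the choice of $\rho$ gives
\[
|F(re^{i\theta})-e^{ia_r(\theta)}|<\eps,\qquad|f(re^{i\theta})-e^{ia(\theta)}|<\eps.
\]
So $\|F-f\|\le\|a-b\|+2\eps$. Proposition~\ref{pro:channel} provides $\tilde f\in\PP$ with $\|\tilde f-F\|\le8\eps$. Since $f(K)$ is compact in $\hyp^2$, all three inequalities hold once $\eps$ is small enough.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorems~\ref{teo:A} and~\ref{teo:B}]
\step{1}{Necessity}
Let $h$ be the boundary value of an orientation-preserving diffeomorphism $f$ of $\dis$ onto $\hyp^2$. Then $h$ has degree one. For $\zeta\in\sph^1$, the fibre $h^{-1}(\zeta)$ is the decreasing intersection of the closures of the connected sets $f^{-1}(\dis\cap B(\zeta,1/k))$. So all fibres are connected, and $h$ is monotone.

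\step{2}{Iteration}
Conversely, let $h$ be monotone with lift $a$. Fix $f_0\in\PP$, a compact set $K\sq\dis$ and $\delta\in(0,1)$. We will construct a harmonic diffeomorphism $f$ with boundary value $h$ and $d(f,f_0)\le\delta$ on $K$. In view of Corollary~\ref{cor:dense}, this proves both theorems.

The functions $b_k(\theta)=(1-2^{-k})a(\theta)+2^{-k}\theta$ are lifts of homeomorphisms, and $\|b_k-a\|=O(2^{-k})$. Let $K\sq K_1\sq K_2\sq\cdots$ be closed discs exhausting $\dis$. Starting from $f_0$ and a lift $a_0$ of its boundary value, Corollary~\ref{cor:step} gives inductively maps $f_k\in\PP$, with lifts $a_k$, such that
\begin{gather*}
\max_{K_k}d(f_k,f_{k-1})<2^{-k}\delta,\qquad\|a_k-b_k\|<2^{-k},\\
\|f_k-f_{k-1}\|\le\|a_{k-1}-b_k\|+2^{-k}.
\end{gather*}
The last quantity is $O(2^{-k})$. Hence $f_k$ converges uniformly on $\cdis$ to a continuous map $f$, which equals $h$ on $\sph^1$. By the first inequality, $f(\dis)\sq\hyp^2$ and $d(f,f_0)\le\delta$ on $K$. By (H2), $f$ is harmonic and the convergence is smooth on compact subsets of $\dis$.

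\step{3}{The limit is a diffeomorphism}
The map $f\colon\dis\to\hyp^2$ is proper of degree one, hence onto. The inequalities $w_k\ge w_\dis$ and $e^{2w_k}\ge|q_k|$ pass to the limit. So $f_z\ne0$, and the data $(w,q)$ of $f$ satisfy $e^{2w}\ge|q|$. At the zeros of $q$ the Jacobian is positive.

If $q\not\equiv0$, consider the non-negative function $u=2w-\log|q|$ on the connected set $\{q\ne0\}$. By \eqref{eq:boch}, it satisfies $\Delta u=4|q|\sinh u$. By the strong maximum principle, either $u>0$ or $u\equiv0$. In the second case the Jacobian of $f$ would vanish identically, which is impossible for a surjective map by Sard's theorem.

Thus $f$ is a proper local diffeomorphism onto $\hyp^2$, hence a diffeomorphism. If $h$ is a homeomorphism, then $f$ is a continuous bijection of $\cdis$, hence a homeomorphism. Orientation-reversing homeomorphisms reduce to this case by a reflection.
\end{proof}

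\section{Existence in any dimension}\label{sec:high}

We fix $\beta\in(0,1)$, and we put $s=m-1-\beta$ and $y(z)=1-|z|$ for $z\in\hyp^m$. The letters $c,C$ denote positive constants depending only on $m$, $\beta$ and the constant $A$ in \eqref{eq:star}.

\subsection{Barriers}

\begin{lem}\label{lem:bar}
For $\xi\in\sph^{m-1}$ and $r\in(0,\frac14]$, there is a positive harmonic function $S_{\xi,r}$ on $\hyp^m$ such that
\begin{enumerate}
\item $S_{\xi,r}\ge y^{-\beta}$ on $\hyp^m\cap\pd B(\xi,r)$;
\item $S_{\xi,r}\le Cr^sy^{1-m}$ on $\hyp^m$;
\item $S_{\xi,r}(z)\to0$ as $z\to\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
The Poisson kernel $P(z,\zeta)=\big((1-|z|^2)/|z-\zeta|^2\big)^{m-1}$ is harmonic in $z$ for the hyperbolic metric. Let $\Sigma=\{\zeta\in\sph^{m-1}:r<|\zeta-\xi|<2r\}$ and
\[
S(z)=\int_\Sigma P(z,\zeta)\,\big(|\zeta-\xi|-r\big)^{-\beta}\,d\zeta.
\]
Since $\beta<1$, the density has integral at most $Cr^s$. As $P\le Cy^{1-m}$, we obtain (2). Item (3) holds because $\xi\notin\overline\Sigma$.

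Let $z\in\hyp^m\cap\pd B(\xi,r)$, so that $y=y(z)\le r$. The points $\zeta\in\sph^{m-1}$ with $r<|\zeta-\xi|<r+y$ and $|\zeta-z|\le Cy$ form a subset of $\Sigma$ of measure at least $cy^{m-1}$. On this subset the density is at least $y^{-\beta}$, and $P(z,\zeta)\ge cy^{1-m}$. Hence $S(z)\ge cy^{-\beta}$, and we take $S_{\xi,r}=S/c$.
\end{proof}

\subsection{A uniform estimate}
Let $h$ satisfy \eqref{eq:star}. For $k\in\mathbb N$, the point $\tanh(k/2)\,h(\zeta)$ lies at distance $k$ from $0$ on the ray towards $h(\zeta)$. By (H3), there is a harmonic map $f_k\colon\hyp^m\to\hyp^n$ with boundary value $\tanh(k/2)\,h$. It has bounded image in $\hyp^n$.

\begin{pro}\label{pro:est}
For every $k$ and every $z\in\hyp^m$, we have $d(0,f_k(z))\le Cy(z)^{-\beta}$.
\end{pro}
\begin{proof}
The function $y^\beta d(0,f_k)$ vanishes on $\sph^{m-1}$, so it attains its maximum $Q$ at an interior point $z_0$. Put $y_0=y(z_0)$ and
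\[
t=d(0,f_k(z_0))=Qy_0^{-\beta}\ge Q.
\]
We may assume $Q\ge8$.

\step{1}{A subharmonic function with small support at infinity}
Let $\omega\in\sph^{n-1}$ be the endpoint of the ray from $0$ through $f_k(z_0)$. Let $\mathcal C\ni0$ be the closed half-space bounded by the hyperplane orthogonal to this ray at distance $t/2$ from $0$. By (H1), the function $v=d(f_k,\mathcal C)$ is subharmonic. It is continuous on the closed ball, and
\[
v\le d(0,f_k)\le Qy^{-\beta},\qquad v(z_0)=t/2.
\]
A ray from $0$ leaves $\mathcal C$ only if its angle $\vartheta$ with $\omega$ satisfies $\cos\vartheta>\tanh(t/2)$. Its endpoint is then within $2e^{-t/2}$ of $\omega$. Hence $v$ vanishes on $\sph^{m-1}$ outside the compact set
\[
E=\{|h-\omega|\le2e^{-t/2}\}.
\]

\step{2}{Comparison}
By \eqref{eq:star}, the set $E$ is covered by finitely many balls $B(\xi_i,r_i)$ with
\[
\sum r_i^s\le Ct^{-s/\beta}=CQ^{-s/\beta}y_0^s.
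\]
If some $r_i\ge y_0/4$, this already bounds $Q$. Otherwise, $z_0$ belongs to the open set $U=\hyp^m\setminus\bigcup\overline B(\xi_i,r_i)$. At points of $\pd U\cap\sph^{m-1}$ we have $v=0$. At the other points of $\pd U$ we have $v\le Q\sum S_{\xi_i,r_i}$, by Lemma~\ref{lem:bar}(1). The maximum principle and Lemma~\ref{lem:bar}(2) give
\[
\frac t2=v(z_0)\le CQy_0^{1-m}\sum r_i^s\le CQ^{1-s/\beta}y_0^{-\beta}=Ct\,Q^{-s/\beta}.
\]
Since $s>0$, it follows that $Q\le C$.
\end{proof}

\subsection{Boundary values}

\begin{proof}[Proof of Theorem~\ref{teo:C}]
By Proposition~\ref{pro:est} and (H2), a subsequence of $f_k$ converges to a harmonic map $f$. It satisfies $d(0,f(z))\le Cy(z)^{-\beta}\le Ce^{\beta d(0,z)}$.

Fix $\xi\in\sph^{m-1}$ and a small $\eps>0$. Let $\mathcal C$ be the closed half-space whose ideal boundary is $\sph^{n-1}\cap\overline B(h(\xi),\eps)$. Its Euclidean diameter is $O(\eps)$. Choose $r\le\frac14$ such that $|h-h(\xi)|\le\eps/2$ on $\sph^{m-1}\cap\overline B(\xi,r)$. For large $k$, the subharmonic function $v_k=d(f_k,\mathcal C)$ vanishes on this cap. Moreover, $v_k\le Q'y^{-\beta}$, where $Q'=C+d(0,\mathcal C)$ does not depend on $k$.

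By Lemma~\ref{lem:bar}(1) and the maximum principle, $v_k\le Q'S_{\xi,r}$ on $\hyp^m\cap B(\xi,r)$. The same bound holds for $d(f,\mathcal C)$, which therefore tends to $0$ at $\xi$ by Lemma~\ref{lem:bar}(3). So every limit point of $f(z)$ as $z\to\xi$ lies within $O(\eps)$ of $h(\xi)$. As $\eps$ and $\xi$ are arbitrary, $f$ has boundary value $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
In this proof, constants may depend on $h$. Let $E=\{|h-\omega|\le\eps\}$. It suffices to check \eqref{eq:star} for small $\eps$.

In case (1), $E$ has diameter at most $C|\log\eps|^{-\alpha}$. Covering it by a single ball gives \eqref{eq:star} with $\beta=1/\alpha$.

In case (2), let $\alpha$ be a H\"older exponent of $h$ and put $r=\eps^{1/\alpha}$. Take a maximal $r$-separated subset of $E$, with $N$ points. The balls of radius $r$ around these points cover $E$. The caps of radius $r/2$ around them are disjoint and lie in $\{|h-\omega|\le C\eps\}$, so $Nr^{m-1}\le C\eps^\gamma$. Hence
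\[
\mathcal H^s_\infty(E)\le Nr^s\le C\eps^{\gamma-\beta/\alpha},
\]
which implies \eqref{eq:star} for $0<\beta<\min\{1,\alpha\gamma\}$.

In case (3), let $u$ be a non-constant coordinate function of $h$. By analyticity, every point has a coordinate box on which $|\pd_1^\ell u|\ge c>0$ for some $\ell\ge1$. By van der Corput's sublevel estimate and Fubini's theorem, the set $\{|u-\lambda|\le\eps\}$ meets this box in a set of measure at most $C\eps^{1/\ell}$, uniformly in $\lambda\in\R$. Finitely many boxes cover the sphere, so we are in case (2).
\end{proof}

\begin{oss}\label{oss:open}
Some hypothesis on $h$ is needed. If $h\equiv\omega$ is constant, then (H1) and the maximum principle confine any harmonic extension to arbitrarily small half-spaces around $\omega$, so none exists. On the other hand, Theorem~\ref{teo:A} shows that \eqref{eq:star} is not necessary, since it covers maps which are constant on arcs. We do not know whether every non-constant continuous map $\sph^{m-1}\to\sph^{n-1}$ has a harmonic extension.
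\end{oss}

\end{document}
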